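\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}

\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\A}{\mathcal{A}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Convexity of the free boundary]{Convexity of the free boundary for the Faber--Krahn problem in a convex box}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a set which minimizes the first Dirichlet eigenvalue among the subsets of given volume of a bounded convex domain in $\R^n$ is convex and unique up to translation. Its free boundary is analytic in every dimension. The proof also gives a Brunn--Minkowski inequality for the first eigenvalue in which the volume stays under control.
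\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Problem}

Let $\Omega\subset\R^n$, $n\ge2$, be a bounded convex open set and let $0<m<|\Omega|$. The Faber--Krahn problem in the box $\Omega$ is
\begin{equation}\label{FK}
\min\{\lambda_1(D):\ D\subset\Omega\ \text{open},\ |D|\le m\},
\end{equation}
where $\lambda_1$ is the first Dirichlet eigenvalue of the Laplacian. If a ball of volume $m$ fits into $\Omega$, it is a minimizer. Otherwise a minimizer presses against $\partial\Omega$, and its eigenfunction solves a free boundary problem of Bernoulli type:
$$
-\Delta u=\lambda_1u\ \text{ in }D,\qquad u=0\ \text{ on }\partial D,\qquad |\nabla u|=\text{const}\ \text{ on }\partial D\cap\Omega .
$$

A quasi-open minimizer exists by \cite{BD}. Its eigenfunction is locally Lipschitz \cite{BHP}, so the minimizer is open. The reduced free boundary is analytic \cite{BL}. Whether the minimizer inherits the convexity of $\Omega$ is asked in Henrot's book \cite[Section 3.4]{H}. To our knowledge this has remained open even in the plane.

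Mikayelyan and Shahgholian \cite{MS} proved convexity for an exterior problem involving the perimeter. For the exterior Bernoulli problem see \cite{HS}. The argument of \cite{MS} has two parts. The convex hull of a solution is shown to be a subsolution, and a dilated copy of the hull is then compared with the solution. The second part has no counterpart for (\ref{FK}). There is no fixed inner boundary and no comparison principle, and passing to the hull lowers the eigenvalue only at the price of more volume. The same obstacle is met for drops of fixed volume in a convex potential, see \cite{M3}, \cite{DG}, \cite{BDG}.

Our main result answers the question in all dimensions, for all volumes, and with no regularity assumption on $\partial\Omega$.

\begin{thmA}
Problem (\ref{FK}) has a convex minimizer $K$, and $|K|=m$. Every minimizer is a translate of $K$, up to a set of zero capacity. The free boundary $\partial K\cap\Omega$ is an analytic hypersurface.
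\end{thmA}

Translations cannot be excluded, as a long rectangle shows. For strictly convex $\Omega$ see Corollary \ref{strict}. The method also gives the following inequality.

\begin{thmB}
Let $D_0,D_1\subset\R^n$ be non-empty bounded open sets and $0\le t\le1$. There is a convex open set $K\subset(1-t)\cov(D_0)+t\cov(D_1)$ with
$$
|K|=|D_0|^{1-t}|D_1|^t,\qquad \lambda_1(K)\le(1-t)\lambda_1(D_0)+t\lambda_1(D_1).
$$
\end{thmB}

For convex $D_0,D_1$ this strengthens the inequality of Brascamp and Lieb \cite{BrL}, where $K$ is the whole Minkowski combination and may have much larger volume. For $D_0=D_1$ it says that any set can be replaced, inside its own convex hull, by a convex set of equal volume without raising $\lambda_1$.

We replace the comparison principle by a calibration. After regularizing the volume term we find one log-concave solution $u$. The paraboloids that enclose the subgraph of $\log u^2$ define a vector field in this subgraph. Carrying the field to the subgraph of a competitor by an optimal transport map, we show that $u$ is a global minimizer.

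Several ideas are borrowed. The decomposition of the subgraph into simplices spanned by contact points is modelled on the stratification by round balls of Kulkarni and Pinkall \cite{KP}. The estimate on these simplices follows the convex envelope method of \cite{ALL}, and it plays the role of the concavity of $1/\kappa$ along segments in \cite{MS}. Transporting a calibrating field is Gromov's idea for the isoperimetric inequality, used for Sobolev-type inequalities in \cite{C}, \cite{CNV}. The treatment of the potential term is McCann's displacement convexity \cite{M2}. Producing one concave solution by a concavity-preserving process goes back at least to \cite{LV}.

The proof uses that the Dirichlet integrand is quadratic, and we do not treat the $p$-Laplacian. A perimeter term is covered only in the plane, see Corollary \ref{hullcor}.

\subsection{Notations}

We use the following symbols.

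\begin{tabbing}
$X=(x,s)$ \hspace{16mm}\= a point of $\R^n\times\R$,\\
$e_1,\dots,e_n,e_s$ \> the standard basis of $\R^n\times\R$,\\
$z_x$, $z_s$ \> the horizontal and vertical parts of a vector $z$,\\
$d\nu$ \> the measure $e^s\,dx\,ds$,\\
$E_v$ \> $\{(x,s):e^s<v(x)^2\}$, so that $\nu(E_v)=\int v^2dx$,\\
$\cov(D)$ \> the convex hull of $D$,\\
$D^{\rm sing}w$ \> the singular part of the gradient of a $BV$ function $w$.
\end{tabbing}

\subsection{Organization of the paper}

Section \ref{secreg} provides a log-concave solution of a regularized problem. The calibrating field is built in Section \ref{secconc}, and the resulting energy estimate is derived in Section \ref{secenergy}. In Section \ref{secmain} we remove the regularization and prove Theorems A and B.

\section{A regularized problem}\label{secreg}

In Sections \ref{secreg}--\ref{secenergy} we fix a convex function $g(x,s)=V(x)+\gamma(s)$ such that
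\begin{itemize}
\item $V\ge0$ is smooth and $a_0I\le D^2V\le a_1I$, with $0<a_0\le a_1$;
\item $\gamma\ge0$ is smooth, convex and non-increasing, and $\gamma''$ has compact support.
\end{itemize}
The function $h(\rho)=\int_{-\infty}^{\log\rho}\gamma(s)e^sds$ is non-decreasing and concave, and $h(0)=0$. For $v\in H^1(\R^n)$ with $\int v^2=1$ put
$$
F(v)=2\int|\nabla v|^2dx+\int_{E_v}g\,d\nu=\int\big(2|\nabla v|^2+Vv^2+h(v^2)\big)dx .
$$

\begin{lemma}\label{exist}
There are a smooth function $W$ on $\R^n$ and constants $0<c\le C$ such that $cI\le D^2W\le CI$, the function $u=e^{-W/2}$ has $\int u^2=1$, and
\begin{equation}\label{EL}
\Delta W-\tfrac12|\nabla W|^2=f(x,-W),\qquad f:=\mu-g,
\end{equation}
for a constant $0\le\mu\le F(u)$.
\end{lemma}

\begin{proof}
We use the following property of ground states. If $a_0I\le D^2U\le a_2I$, then the ground state $e^{-W/2}$ of $-2\Delta+U$ satisfies
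$$
\sqrt{a_0}\,I\le D^2W\le\sqrt{a_2}\,I .
$$
Indeed, $e^{2t\Delta}$ turns a lower or upper bound $\kappa$ for $D^2W$ into the bound $\kappa/(1+2t\kappa)$, see \cite[Theorem 4.3]{BrL}. Multiplication by $e^{-tU}$ adds $2tD^2U$. By Trotter's formula the semigroup of $-2\Delta+U$ preserves the two bounds, and the ground state is the limit of the normalized orbit of a Gaussian.

Let $\mathcal C$ be the class of functions $u=e^{-W/2}$ with $\int u^2=1$ and $\sqrt{a_0}\,I\le D^2W\le CI$, where $C$ is large. For $u\in\mathcal C$ put $U=V+\gamma(-W)$. Then
$$
D^2U=D^2V+|\gamma'(-W)|D^2W+\gamma''(-W)\nabla W\otimes\nabla W .
$$
The normalization gives $-\min W\le\frac n2\log C$, and $|\nabla W|^2\le2C(W-\min W)$. Since $\gamma''$ has compact support,
$$
a_0I\le D^2U\le\big(a_1+O(C\log C)\big)I\le C^2I .
$$
So the normalized ground state $\tilde u$ of $-2\Delta+U$ belongs to $\mathcal C$.

Along a minimizing sequence for $F$ in $\mathcal C$ the minimum points of $W$ stay bounded, because $F(u)\ge\int Vu^2$. Hence $F$ has a minimizer $u$ in $\mathcal C$. Let $Q(v)=\int(2|\nabla v|^2+Uv^2)dx$ for the corresponding $U$. By the concavity of $h$,
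$$
0\le F(\tilde u)-F(u)\le Q(\tilde u)-Q(u)\le0 .
$$
Thus $u=\tilde u$. This is (\ref{EL}) with $\mu=Q(u)$, and $\mu\le F(u)$ since $\rho h'(\rho)\le h(\rho)$. Smoothness follows from the equation.
\end{proof}

We keep this $u$ fixed and write
$$
\K=E_u=\{s<-W(x)\},\qquad\Sigma=\partial\K,\qquad d(x,s)=-W(x)-s .
$$
The set $\K$ is convex and $d$ is the depth below $\Sigma$. The function $f$ is concave and $0\le\partial_sf\le\sup|\gamma'|$.

\section{A concavity result}\label{secconc}

Let $\A$ be the set of affine functions $\ell$ on $\R^{n+1}$ with $\ell\le-|x|^2/2$ on $\Sigma$. For $\ell\in\A$ the set $\{\ell+|x|^2/2\le0\}$ is a solid paraboloid containing $\K$. Define
$$
\varphi=\sup_{\ell\in\A}\ell\quad\text{on }\overline\K .
$$
This function is convex. In $\K$ we put
\begin{gather*}
r=\sqrt{-2\varphi-|x|^2},\qquad\alpha=1/\partial_s\varphi,\qquad N=D^2\varphi,\\
\xi=\alpha(x+\nabla_x\varphi),\qquad\tau=-\tfrac12\big(|\xi|^2+\alpha^2r^2\big),\qquad Z=(\xi,\tau).
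\end{gather*}
To a vector $Z=(\xi,\tau)$ we attach the matrix
$$
\Pi=\Pi(Z)=\begin{pmatrix}I&-\xi\\-\xi^T&-2\tau\end{pmatrix},
$$
which depends affinely on $Z$. For our field,
\begin{equation}\label{Pi}
\Pi=\sum_{i=1}^n\hat e_i\otimes\hat e_i+\alpha^2r^2\,e_s\otimes e_s>0,\qquad\hat e_i=e_i-\xi_ie_s .
\end{equation}

\begin{lemma}\label{hull}
We have $\varphi\in C^{1,1}_{loc}(\K)$, and the following hold in $\K$.
\begin{itemize}
\item[(i)] $c\le\alpha\le C$, \ $2d/C\le r^2\le2d/c$, \ and $|\xi-\nabla W(x)|\le C'\sqrt d$.
\item[(ii)] $r(x,s)\ge\dist(x,\{W\ge-s\})$ and $\alpha(x,s)\le\max_{\{W\le-s\}}\Delta W$.
\item[(iii)] $\alpha\big(n+\Tr(\Pi N)\big)+\tau\le f$ almost everywhere.
\end{itemize}
\end{lemma}

\begin{proof}
For $\ell=a\cdot x+\beta s+b$ let
$$
\omega(x)=\beta W(x)-\tfrac12|x|^2-a\cdot x-b .
$$
Then $\ell\in\A$ means $\omega\ge0$, and we have
$$
-2\ell(X)-|x|^2=2\omega(x)+2\beta d .
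$$
The functions of $\A$ are negative in the open set $\K$. Hence the supremum defining $\varphi(X)$ is attained for $X\in\K$. We call a maximizer \emph{optimal at $X$}.

{\bf Step 1:} The growth of $W$ forces $\beta\ge1/C$. For every $x$ there is $\ell\in\A$ with $\beta=1/c$ and $\omega(x)=0$. Thus an optimal $\ell$ satisfies
$$
2d/C\le r^2=2\omega(x)+2\beta d\le2d/c .
$$
It follows that $\beta\le1/c$ and $\omega(x)\le d/c$. Since $\omega\ge0$ and $D^2\omega\le(C/c)I$, we get
$$
|\beta\nabla W(x)-x-a|^2=|\nabla\omega(x)|^2\le2Cd/c^2 .
$$
This proves (i), once we know that $\varphi$ is differentiable. The section of the optimal paraboloid at height $s$ is the ball with center $-a$ and radius $(r^2+|x+a|^2)^{1/2}$. It contains $\{W<-s\}$, which gives the first part of (ii).

{\bf Step 2:} In this step we replace $W$ by a smooth convex function with
$$
W(x)/|x|^2\to\infty,\qquad\Delta W-\tfrac12|\nabla W|^2\le f(x,-W)+\varepsilon ,
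$$
and keep the notation. Fix $X\in\K$ and an optimal $\ell$. We have $\beta>0$ and $\omega\ge\frac\beta2W-\text{const}$, so the contact set $\{(x,-W(x)):\omega(x)=0\}$ is compact. The point $X$ lies in its convex hull. Otherwise we could add to $\ell$ a small affine function that is positive at $X$ and negative on the contact set, and stay in $\A$. So
$$
X=\sum_i\theta_iX_i,\qquad\theta_i>0,\qquad\sum_i\theta_i=1,
$$
with affinely independent contact points $X_i=(x_i,s_i)$. Let $L$ be the span of the vectors $X_i-X$.

Compute $\alpha$ and $Z$ with $\ell$ in place of $\varphi$. Then $\alpha=1/\beta$, and the field is $Z^\ell(X')=\alpha X'+\text{const}$. At a contact point $\nabla\omega=0$ and $D^2\omega\ge0$, so
$$
Z^\ell(X_i)=\big(\nabla W(x_i),-\tfrac12|\nabla W(x_i)|^2\big),\qquad D^2W(x_i)\ge\alpha I .
$$
Some $s_i$ is at least $s$, and this gives the second part of (ii).

Put $\Pi=\Pi(Z^\ell(X))$, $\Pi_i=\Pi(Z^\ell(X_i))$ and $A_iz=z_x-z_s\nabla W(x_i)$. Then $\Pi=\sum\theta_i\Pi_i$ and
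$$
\Pi_iz=\big(A_iz,-\nabla W(x_i)\cdot A_iz\big),\qquad\Pi_iz\cdot z=|A_iz|^2 .
$$
Moreover $(\Pi_i-\Pi)z\cdot z=-2\alpha z_s\,z\cdot(X_i-X)$. Hence
\begin{equation}\label{isom}
|A_iz|^2=\Pi z\cdot z\qquad\text{for all }z\in L^\perp\text{ and all }i .
\end{equation}
For weights $\theta'$ near $\theta$ with sum $1$, and for small $z\in L^\perp$, let
$$
X'=\sum_i\theta_i'\big(x_i+A_iz,\,-W(x_i+A_iz)\big).
$$
To first order $X'-X=\sum(\theta_i'-\theta_i)X_i+\Pi z$. Since $\Pi>0$, we have $\R^{n+1}=L\oplus\Pi L^\perp$. So $(\theta',z)$ are smooth local coordinates near $X$. By the convexity of $\varphi$,
$$
0\le(\varphi-\ell)(X')\le\sum_i\theta_i'\,\omega(x_i+A_iz).
$$
Thus a smooth function touches $\varphi$ from above at $X$. Its Hessian $N^+\ge0$ vanishes on $L$ and satisfies
$$
N^+\Pi z\cdot\Pi z=\sum_i\theta_i\,D^2\omega(x_i)A_iz\cdot A_iz,\qquad z\in L^\perp .
$$

Choose a basis $\{z^j\}$ of $L^\perp$ that is orthonormal for $\Pi$, and extend it to such a basis of $\R^{n+1}$. The added vectors are mapped by $\Pi$ into $L$. By (\ref{isom}), for each $i$ the vectors $A_iz^j$ are orthonormal in $\R^n$. Therefore
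$$
\Tr(\Pi N^+)=\sum_jN^+\Pi z^j\cdot\Pi z^j\le\sum_i\theta_i\Delta\omega(x_i)=\frac1\alpha\sum_i\theta_i\Delta W(x_i)-n .
$$
Also $\tau(X)=-\frac12\sum\theta_i|\nabla W(x_i)|^2$, because $Z^\ell$ is affine. Using the concavity of $f$ we arrive at
\begin{equation}\label{upper}
\alpha\big(n+\Tr(\Pi N^+)\big)+\tau\le\sum_i\theta_if(X_i)+\varepsilon\le f(X)+\varepsilon .
\end{equation}
A convex function that is touched from above at every point by a smooth function is $C^1$. So $\alpha$ and $\Pi$ are continuous and positive, and (\ref{upper}) bounds $N^+$ locally. Hence $\varphi\in C^{1,1}_{loc}$, and (\ref{upper}) holds almost everywhere with $N$ in place of $N^+$.

{\bf Step 3:} Return to the original $W$. Let $W_\eta=W+\eta P$, where $P=(1+|x|^2)^j$, $j\ge2$ and $2jc>\sup|\gamma'|$. Then
$$
\Delta W_\eta-\tfrac12|\nabla W_\eta|^2-f(x,-W_\eta)\le\eta\big(\Delta P-\nabla W\cdot\nabla P+P\sup|\gamma'|\big).
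$$
The bracket is bounded above, since $x\cdot\nabla W\ge c|x|^2-|\nabla W(0)||x|$. So Step 2 applies to $W_\eta$ with $\varepsilon=O(\eta)$.

The corresponding functions satisfy $\varphi_\eta\ge\varphi$. Suppose that $\eta\to0$, $X_\eta\to X\in\K$, and $\ell_\eta$ is optimal for $\varphi_\eta$ at $X_\eta$. Then the $\ell_\eta$ are bounded. Each of their limits lies in $\A$ and is optimal at $X$. Thus $\varphi_\eta\to\varphi$ locally uniformly. By Step 1 and (\ref{upper}), the $\varphi_\eta$ are locally bounded in $C^{1,1}$. Now (ii) and (iii) pass to the limit.
\end{proof}

We record some identities. Put
$$
p=-\nabla r=\frac{(\xi,1)}{\alpha r},\qquad G=Dp,\qquad\Psi(p)=\frac{1+|p_x|^2}{2p_s}\quad(p_s>0).
$$
Direct differentiation gives
\begin{equation}\label{ident}
Z=\nabla\Psi(p),\qquad D^2\Psi(p)=\alpha r\,\Pi,\qquad G=\frac{N+\Pi^{-1}}r ,
\end{equation}
where $\Pi^{-1}=\sum_{i\le n}e_i\otimes e_i+p\otimes p$. In particular $\Psi$ is convex and $G>0$. The map $p$ is injective and locally bi-Lipschitz from $\K$ onto an open subset of $\{p_s>0\}$. Next put
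$$
M=DZ=D^2\Psi(p)\,G=\alpha(I+\Pi N),\qquad q=\dv Z+\tau-f,\qquad\sigma=M-qI .
$$
The matrix $M$ is self-adjoint for the scalar product defined by $G$, and its eigenvalues are at least $\alpha$. Part (iii) of Lemma \ref{hull} says exactly that
\begin{equation}\label{qalpha}
q\le\alpha .
\end{equation}
Hence $G\sigma$ is symmetric and non-negative.

In $\K$ we have $|x|^2+d\le C'(1+|s|)$. So Lemma \ref{hull} bounds $|Z|$, $\Tr(\Pi N)$ and $|q|$ by a polynomial in $|s|$. Since $|\Pi N|\le|\Pi|^{1/2}|\Pi^{-1}|^{1/2}\Tr(\Pi N)$, we can bound $|M|$ and $|\sigma|$ by such a polynomial times $1+d^{-1/2}$. Consequently
\begin{equation}\label{integr}
M,\ \sigma\in L^{3/2}(\K,\nu).
\end{equation}
The field $Z$ is continuous up to $\Sigma$, where it equals $(\nabla W,-\frac12|\nabla W|^2)$. The divergence theorem gives
\begin{equation}\label{calib}
\int_\K(\Tr M+\tau)\,d\nu=\frac12\int|\nabla W|^2e^{-W}dx=2\int|\nabla u|^2dx .
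\end{equation}

The next lemma says that $\sigma$ exerts no force on $\Sigma$. It uses that (\ref{EL}) is an equality.

\begin{lemma}\label{traction}
For every bounded set $Q\subset\K$,
$$
\lim_{\delta\to0}\frac1\delta\int_{Q\cap\{\delta<d<2\delta\}}|\sigma^T\nabla d|\,dX=0 .
$$
\end{lemma}

\begin{proof}
We use $(x,d)$ as coordinates, with $x$ in a bounded set and $d<1$. Let $N_{ss}=\partial_s^2\varphi$ and $\mathcal R=d(1+N_{ss})$. The function $\partial_s\varphi$ is bounded and monotone in $s$. So the integral of $N_{ss}$ over $0<d<2\delta$ tends to $0$ boundedly for each $x$. It follows that the averages of $\mathcal R$ and $\sqrt{\mathcal R}$ over the layer $\{\delta<d<2\delta\}$ tend to $0$.

By (\ref{Pi}) and Lemma \ref{hull} we have $N\hat e_i\cdot\hat e_i\le C'$, and hence $|N|\le C'(1+N_{ss})$. Further,
$$
\sigma^T=(\alpha-q)I+\alpha N\Pi,\qquad-\Pi\nabla d=\sum_i(\partial_iW-\xi_i)\hat e_i+\alpha^2r^2e_s .
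$$
With Lemma \ref{hull}(i) this gives
$$
|\sigma^T\nabla d|\le C'\big(\alpha-q+\sqrt{\mathcal R}+\mathcal R\big).
$$

It remains to treat the non-negative function $\alpha-q$. Put $\xi^d(x)=\xi(x,-W(x)-d)$. From $M=\alpha(I+\Pi N)$ we get
\begin{align*}
\dv_x\xi^d&=n\alpha+\alpha\sum_iN\hat e_i\cdot(e_i-\partial_iW\,e_s)\\
&=\alpha\big(n+\Tr(\Pi N)\big)+O\big(\sqrt{\mathcal R}+\mathcal R\big).
\end{align*}
Therefore
$$
\alpha-q=f-\tau-\dv_x\xi^d+O\big(\sqrt{\mathcal R}+\mathcal R\big).
$$
As $d\to0$, we have $\xi^d\to\nabla W$ uniformly. So $f-\tau-\dv_x\xi^d$ converges in distributions to $f(x,-W)+\frac12|\nabla W|^2-\Delta W$, which is $0$. Testing with a non-negative cut-off function of $x$ finishes the proof.
\end{proof}

\section{An energy estimate}\label{secenergy}

We use the following theorem of Brenier and McCann, see \cite{M1} and \cite[Section 4]{M2}. Let $\rho_0,\rho_1$ be probability densities on $\R^{n+1}$. There is a convex function $\psi$ whose gradient pushes $\rho_0$ to $\rho_1$. The gradient of its Legendre transform $\chi$ is an almost everywhere inverse. At $\rho_0$-almost every point the Alexandrov Hessian $D^2\psi$ is positive definite, and
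$$
\rho_1(\nabla\psi)\det D^2\psi=\rho_0,\qquad D^2\chi(\nabla\psi)=(D^2\psi)^{-1}.
$$

Let $v\in H^1(\R^n)$ be bounded with bounded support and $\int v^2=1$. Apply the theorem to the image $\pi$ of $\nu|_\K$ under $p$, and to $\nu|_{E_v}$. Put
$$
Y=\nabla\psi\circ p,\qquad T=p^{-1}\circ\nabla\chi,\qquad\Xi(X)=Y(X)-X,\qquad B=D^2\psi(p)\,G .
$$
Then $Y$ pushes $\nu|_\K$ to $\nu|_{E_v}$, and $T$ is its inverse. The matrix $B$ is the approximate differential of $Y$. It is self-adjoint for $G$, and its eigenvalues $b_1,\dots,b_{n+1}$ are positive. The Jacobian equation reads
\begin{equation}\label{MA}
\Xi_s=-\log\det B .
\end{equation}
The horizontal part of $Y$ is bounded, $Y_s$ is bounded above, and $\Xi\in L^3(\K,\nu)$.

\begin{lemma}\label{energy}
The quantity
$$
\delta(v):=2\int|\nabla v|^2dx-2\int|\nabla u|^2dx+\int_\K\nabla g\cdot\Xi\,d\nu
$$
satisfies
\begin{equation}\label{deficit}
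F(v)-F(u)\ge\delta(v)\ge\int_\K\alpha\sum_i\Big(\frac1{b_i}-1+\log b_i\Big)d\nu\ge0 .
\end{equation}
If $E_v$ is open and $\eta\in C_c^\infty(\K)$, then $\eta\circ T\in BV_{loc}(E_v)$ and
\begin{equation}\label{sing}
\int_{E_v}e^s\,d|D^{\rm sing}(\eta\circ T)|\le C_\eta\,\delta(v).
\end{equation}
Here $C_\eta$ depends only on $\sup|\nabla\eta|$ and on upper bounds for $\alpha^{\pm1}$, $r^{\pm1}$ and $|\xi|$ on $\supp\eta$.
\end{lemma}

\begin{proof}
The first inequality in (\ref{deficit}) follows from $g(Y)\ge g+\nabla g\cdot\Xi$.

{\bf Step 1:} We claim that
\begin{equation}\label{Eside}
\delta_1:=2\int|\nabla v|^2dx-\int_\K\big(\Tr(MB^{-1})+\tau\big)d\nu\ge0 .
\end{equation}
Let $Z'=(\xi',\tau')$ be a smooth bounded field with bounded derivatives and $\tau'\le-\frac12|\xi'|^2$. Integration by parts gives
\begin{equation}\label{gauss}
\int_{E_v}(\dv Z'+\tau')\,d\nu=\int_{\{v\ne0\}}\big(\tau'v^2-2v\,\xi'\cdot\nabla v\big)dx\le2\int|\nabla v|^2dx ,
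\end{equation}
where in the middle integral $Z'$ is evaluated at $(x,\log v^2)$. We apply this to approximations of $\nabla\Psi(\nabla\chi)$.

The sets
$$
Q_j=\{p:\ p_s>0,\ -\partial_s\Psi(p)\le j,\ |p|\le R_j\}
$$
are compact and convex. Since $\tau\in L^1(\K,\nu)$, we can choose $R_j\uparrow\infty$ so that $\pi(\R^{n+1}\setminus Q_j)=o(1/j)$. The convex function
$$
X\mapsto\sup_{p\in Q_j}\big(p\cdot X-\psi(p)\big)
$$
has its gradient in $Q_j$. It agrees with $\chi$ to second order almost everywhere on $\{\nabla\chi\in Q_j\}$. Let $\chi_j$ be its mollification at a sufficiently small scale. Then $\nabla\chi_j\to\nabla\chi$ and $D^2\chi_j\to D^2\chi$ almost everywhere in $E_v$, and
$$
\int_{E_v}\partial_s\Psi(\nabla\chi_j)\,d\nu\to\int_\K\tau\,d\nu .
$$
The field $Z'=\nabla\Psi(\nabla\chi_j)$ is admissible in (\ref{gauss}). Its divergence
$$
k_j=\Tr\big(D^2\Psi(\nabla\chi_j)D^2\chi_j\big)\ge0
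$$
converges almost everywhere to $k=\Tr(MB^{-1})\circ T$. Fatou's lemma gives (\ref{Eside}). More precisely, $k$ is integrable and
\begin{equation}\label{excess}
\limsup_{j\to\infty}\int_{E_v}(k_j-k)^+d\nu\le\delta_1 .
\end{equation}

{\bf Step 2:} We claim that
\begin{equation}\label{Kside}
\int_\K\big(\Tr(\sigma(B-I))-q\,\Xi_s\big)d\nu\le\int_\K\nabla g\cdot\Xi\,d\nu .
\end{equation}
For a Lipschitz field $\Theta$ with compact support in $\K$ we have
$$
\int\big(\Tr(M\,D\Theta)-\dv Z\dv\Theta\big)dX=0 .
$$
Take $\Theta=e^s\zeta\,\Xi'$, where $\Xi'$ is a locally Lipschitz field and $\zeta\ge0$ is Lipschitz with compact support in $\K$. Using $\dv Z+\tau=q+f$ and $\nabla f=-\nabla g$, we obtain
\begin{equation}\label{stress}
\int\zeta\big(\Tr(\sigma D\Xi')-q\,\Xi'_s-\nabla g\cdot\Xi'\big)d\nu=-\int\sigma^T\nabla\zeta\cdot\Xi'\,d\nu .
\end{equation}
The function $\psi$ is finite on the open set $p(\K)$. Let $\psi_\varepsilon$ be its mollification and take $\Xi'=\nabla\psi_\varepsilon(p)-X$. We have $\Tr(\sigma D^2\psi_\varepsilon(p)G)\ge0$, because $G\sigma\ge0$. So Fatou's lemma gives (\ref{stress}) with $\le$ in place of $=$, with $\Xi$ in place of $\Xi'$, and with $B-I$ in place of $D\Xi'$.

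To remove $\zeta$ we first check that $Y$ is bounded on bounded subsets of $\K$. On such a set $p_s\ge2c'>0$ and $|p_x|\le C'p_s$. Since $p_s\to0$ as $d\to\infty$, we can fix $X_0\in\K$ at which $Y$ is defined and $p_s(X_0)<c'$. The monotonicity inequality
$$
\big(Y-Y(X_0)\big)\cdot\big(p-p(X_0)\big)\ge0
$$
and the boundedness of $Y_x$ now bound $Y_s$ from below.

Take
$$
\zeta=\min\{1,(d-\delta)^+/\delta\}\,\min\{1,(s+R)^+\}.
$$
Let $\delta\to0$ using Lemma \ref{traction}. Then let $R\to\infty$ using $|\sigma||\Xi|\in L^1(\K,\nu)$, which follows from (\ref{integr}). Since $\Tr(\sigma B)\ge0$ and the other terms are integrable, we get (\ref{Kside}).

{\bf Step 3:} By (\ref{calib}), (\ref{Eside}) and (\ref{Kside}),
$$
\delta(v)\ge\delta_1+\int_\K\big(\Tr(MB^{-1})-\Tr M+\Tr(\sigma(B-I))-q\,\Xi_s\big)d\nu .
$$
Choose a $G$-orthonormal basis of eigenvectors of $B$. In this basis the diagonal entries $m_i$ of $M$ are at least $\alpha$. By (\ref{MA}) the integrand equals
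$$
\sum_im_i\Big(b_i+\frac1{b_i}-2\Big)-q\sum_i(b_i-1-\log b_i).
$$
All the brackets are non-negative, and $m_i\ge\alpha\ge q$ by (\ref{qalpha}). So the integrand is at least $\alpha\sum_i(1/b_i-1+\log b_i)$. This proves (\ref{deficit}), and also $\delta_1\le\delta(v)$.

{\bf Step 4:} Extend $\tilde\eta=\eta\circ p^{-1}$ by zero outside $p(\K)$. By (\ref{ident}) we have $G\ge\Pi^{-1}/r$, so $\tilde\eta$ is Lipschitz. Also $D^2\Psi=\alpha r\Pi$ has a positive lower bound on $\supp\tilde\eta$. Hence
$$
|\nabla(\tilde\eta\circ\nabla\chi_j)|\le C_\eta k_j\le C_\eta k+C_\eta(k_j-k)^+ ,
$$
with $C_\eta$ as stated. The functions $\tilde\eta\circ\nabla\chi_j$ converge boundedly to $\eta\circ T$. So (\ref{sing}) follows from (\ref{excess}).
\end{proof}

\section{Convexity of the free boundary}\label{secmain}

For $\Lambda>0$ and non-empty open $D\subset\Omega$ let
$$
J_\Lambda(D)=2\lambda_1(D)+\Lambda|D| .
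$$
By an eigenfunction of $D$ we mean a first eigenfunction $v\ge0$ with $\int v^2=1$, supported in one component of $D$ and extended by zero. It is bounded.

We approximate $J_\Lambda$ by functionals of the kind considered above. For $k\ge2$ let $V_k$ be $|x|^2/k$ plus a mollification of $k\dist(x,\Omega)^2$ at scale $1/k$, with an even kernel. Then
$$
V_k\ge k\dist(x,\Omega)^2,\qquad\max_{\overline\Omega}V_k\to0 .
$$
Put $\varepsilon=1/k$ and $\bar\gamma_k(s)=\Lambda\varepsilon e^{(\varepsilon-1)s}$, so that $\int_{-\infty}^{\log\rho}\bar\gamma_ke^sds=\Lambda\rho^\varepsilon$. Let
$$
\gamma_k(s)=\int_s^\infty(s'-s)\vartheta_k(s')\bar\gamma_k''(s')\,ds'\le\bar\gamma_k(s),
$$
where $0\le\vartheta_k\le1$ is a smooth cut-off function with compact support. If $\vartheta_k=1$ on a large enough interval, then
$$
h_k(\rho)\le\Lambda\rho^\varepsilon\ \text{ for }\rho\ge0,\qquad h_k(\rho)\ge\Lambda\rho^\varepsilon-\varepsilon\ \text{ for }0\le\rho\le1 .
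$$
From now on an index $k$ marks the objects of the previous sections for $g_k=V_k+\gamma_k$. The letters $u$, $W$ and $\K$ will denote limits.

\begin{lemma}\label{limit}
Along a subsequence, $u_k$ converges in $L^2$ to the eigenfunction $u$ of a convex open set $K\subset\Omega$. The set $K$ minimizes $J_\Lambda$, and $F_k(u_k)\to J_\Lambda(K)$.
\end{lemma}

\begin{proof}
Let $v$ be an eigenfunction of an open set $D\subset\Omega$. By Lemma \ref{energy} and H\"older's inequality,
\begin{equation}\label{limsup}
F_k(u_k)\le F_k(v)\le2\lambda_1(D)+\max_{\overline\Omega}V_k+\Lambda|D|^{1-1/k}\to J_\Lambda(D).
\end{equation}
So $u_k$ is bounded in $H^1$ and $\int V_ku_k^2$ is bounded. A subsequence converges in $L^2$ and almost everywhere to a log-concave function $u\in H^1(\R^n)$ that vanishes outside $\overline\Omega$. The interior $K$ of $\{u>0\}$ is convex, and so $u\in H^1_0(K)$. By Fatou's lemma
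$$
\liminf F_k(u_k)\ge2\int|\nabla u|^2dx+\Lambda|K|\ge J_\Lambda(K).
$$
Together with (\ref{limsup}) this shows that $K$ is a minimizer. The choice $D=K$ gives the other two assertions.
\end{proof}

The following lemma settles the case of equality.

\begin{lemma}\label{rigid}
If an open set $D\subset\Omega$ minimizes $J_\Lambda$, then $D$ is a translate of $K$ up to a set of zero capacity.
\end{lemma}

\begin{proof}
The set $D$ is connected, since otherwise we could discard a component. Let $v$ be its eigenfunction. Then $E_v$ is open. By (\ref{deficit}), (\ref{limsup}) and Lemma \ref{limit},
$$
\delta_k(v)\le F_k(v)-F_k(u_k)\to0 .
$$
Put $W=-\log u^2$ and $\K=E_u$.

{\bf Step 1:} We show that on each compact set $Q\subset\K$ the quantities
\begin{equation}\label{bounds}
\alpha_k^{\pm1},\quad r_k^{\pm1},\quad|\xi_k|,\quad|G_k^{\pm1}|
\end{equation}
are bounded uniformly for large $k$.

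The convex functions $W_k$ converge to $W$ locally uniformly in $K$. Since $K$ is convex, $u$ vanishes continuously on $\partial K$, that is, $W\to\infty$ there. By convexity, for each $R$ the sets $\{W_k\le R\}$ lie in a fixed compact subset of $K$ for large $k$. In particular the $u_k$ are uniformly bounded. The constants $\mu_k\le F_k(u_k)$ are bounded, and
$$
\Delta W_k\le\tfrac12|\nabla W_k|^2+\mu_k .
$$
So Lemma \ref{hull}(ii) bounds $\alpha_k$ and $1/r_k$ on $Q$.

Outside a fixed ball we have $-2\Delta u_k+\frac12|x|^2u_k\le0$. Comparison with a multiple of $e^{-|x|^2/8}$ gives $W_k\ge|x|^2/4-C'$ in $\R^n$. Thus $2s-2C'\in\A_k$ and
$$
2s-2C'\le\varphi_k\le0 .
$$
The convex functions $\varphi_k$ therefore have uniformly bounded gradients on $Q$. This bounds $1/\alpha_k$, $r_k$ and $|\xi_k|$. Finally Lemma \ref{hull}(iii), with $f_k\le\mu_k$, bounds $N_k$. Then (\ref{ident}) bounds $G_k^{\pm1}$.

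{\bf Step 2:} Let $\eta\in C_c^\infty(\K)$. For every $\epsilon>0$ there is $C_\epsilon$ such that
$$
|1/b-1|\le\epsilon+C_\epsilon(1/b-1+\log b)\qquad\text{for all }b>0 .
$$
The matrix $B_k$ is self-adjoint for $G_k$. So (\ref{deficit}) and (\ref{bounds}) give
$$
\int_{\supp\eta}|B_k^{-1}-I|\,d\nu\to0 .
$$
The approximate differential of $T_k$ is $B_k^{-1}\circ T_k$. Together with (\ref{sing}), this shows that
$$
D(\eta\circ T_k)-\big((\nabla\eta)\circ T_k\big)dX\to0
$$
in total variation, locally in $E_v$. So $\eta\circ T_k$ is precompact in $L^1_{loc}(E_v)$.

The image of $\nu|_{E_v}$ under $T_k$ is $\nu|_{\K_k}$, which converges in total variation to $\nu|_\K$. By a diagonal argument, a subsequence of $T_k$ converges almost everywhere to a map $T:E_v\to\K$. It satisfies
\begin{equation}\label{flat}
\nabla(\eta\circ T)=(\nabla\eta)\circ T\quad\text{in }E_v,\qquad\text{for all }\eta\in C_c^\infty(\K),
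\end{equation}
in the sense of distributions. Moreover $T_s(x,s)=s$, by (\ref{MA}) and the convergence of $B_k$ to $I$ in measure.

{\bf Step 3:} By (\ref{flat}), each $\eta\circ T$ has a Lipschitz representative. Suppose that $X_0\in E_v$ and $X_1\in\K$ satisfy $(\eta\circ T)(X_0)=\eta(X_1)$ for all $\eta$. This holds with $X_1=T(X_0)$ at almost every $X_0$. Taking for $\eta$ a bump function at $X_1$, we see that near $X_0$ the map $T$ takes values in a compact subset of $\K$. Taking $\eta$ equal to a coordinate function on that subset, we get $DT=I$ near $X_0$. Thus
$$
T(x,s)=(x+a,s)\qquad\text{near }X_0,
$$
for some $a\in\R^n$. By continuity of $\eta\circ T$, the same argument extends this identity to the whole component of $E_v\cap(\K-(a,0))$ that contains $X_0$. This component has the form
$$
O=\big\{(x,s):\ x\in D',\ e^s<\min\{v(x),u(x+a)\}^2\big\},
$$
where $D'$ is a component of $D\cap(K-a)$.

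We claim that $v\le u(\cdot+a)$ in $D'$. If not, there is a non-empty open subset of $E_v$ which lies above $D'$ and outside $\K-(a,0)$. Almost every point of it belongs to a set $O'$ of the same form as $O$, with a vector $a'\ne a$. But $O$ and $O'$ intersect for very negative $s$, which is impossible.

By the claim, $u(x+a)\ge v(x)>0$ for $x\in D\cap\overline{D'}$. So $D'$ is closed in $D$, and hence $D'=D$. Since $u$ and $v$ have the same norm, $v=u(\cdot+a)$ almost everywhere. Thus $D\subset K-a$. The function $u(\cdot+a)$ belongs to $H^1_0(D)$ and is continuous and positive in $K-a$. Therefore $(K-a)\setminus D$ has zero capacity.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $K_\Lambda$ be the convex minimizer of $J_\Lambda$ and let $u_\Lambda$ be its eigenfunction. By Lemma \ref{rigid}, all minimizers have the same volume $m(\Lambda)$.

The function $m(\Lambda)$ is continuous. Indeed, let $\Lambda_j\to\Lambda>0$. A subsequence of $u_{\Lambda_j}$ converges in $L^2$ to a log-concave function. Let $K'$ be the interior of its positivity set. Then
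$$
\lambda_1(K')\le\liminf\lambda_1(K_{\Lambda_j}),\qquad|K'|\le\liminf m(\Lambda_j).
$$
Since $\min J_\Lambda$ is concave in $\Lambda$, it is continuous. So $K'$ minimizes $J_\Lambda$, and $m(\Lambda_j)\to|K'|=m(\Lambda)$.

Comparison with small balls shows that $m(\Lambda)\to0$ as $\Lambda\to\infty$. As $\Lambda\to0$ we have $\lambda_1(K_\Lambda)\to\lambda_1(\Omega)$. Then $u_\Lambda$ converges to the eigenfunction of $\Omega$, and so $m(\Lambda)\to|\Omega|$.

Hence $m(\Lambda)=m$ for some $\Lambda$. Put $K=K_\Lambda$. An open set $D\subset\Omega$ with $|D|\le m$ and $\lambda_1(D)\le\lambda_1(K)$ minimizes $J_\Lambda$, and Lemma \ref{rigid} applies to it. This proves the first two assertions.

For the last one we use two results of \cite{BL} on minimizers of (\ref{FK}). The eigenfunction grows at least linearly away from points of $\partial K\cap\Omega$. The reduced boundary in $\Omega$ is an analytic hypersurface, on which $|\nabla u|$ is constant. Suppose that the tangent cone of $K$ at $x_0\in\partial K\cap\Omega$ is not a half-space. Then $K$ lies in a wedge of opening less than $\pi$ whose edge contains $x_0$. A barrier gives $u(x)=o(|x-x_0|)$, a contradiction. So every point of $\partial K\cap\Omega$ belongs to the reduced boundary.
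\end{proof}

\begin{proof}[Proof of Theorem B]
Let $\Omega=(1-t)\cov(D_0)+t\cov(D_1)$, and put
$$
m=|D_0|^{1-t}|D_1|^t,\qquad\lambda=(1-t)\lambda_1(D_0)+t\lambda_1(D_1).
$$
By the Brunn--Minkowski inequality $m\le|\Omega|$. Fix $\Lambda>0$. Apply Lemma \ref{energy}, with $g_k$, to eigenfunctions $v_0,v_1$ of $D_0,D_1$. Let $Y^0,Y^1$ be the transport maps and $\bar Y=(1-t)Y^0+tY^1$. Averaging the inequalities $\delta_k(v_i)\ge0$ and using the convexity of $g_k$, we get
$$
2\lambda\ge2\int|\nabla u_k|^2dx-\int_{\K_k}\nabla g_k\cdot(\bar Y-X)\,d\nu\ge F_k(u_k)-\int_{\K_k}g_k(\bar Y)\,d\nu .
$$
We have $\bar Y_x\in\overline\Omega$, so $V_k(\bar Y_x)\to0$ uniformly. By H\"older's inequality, with $\varepsilon=1/k$,
$$
\int_{\K_k}\bar\gamma_k(\bar Y_s)\,d\nu\le\Lambda\Big(\int v_0^{2\varepsilon}dx\Big)^{1-t}\Big(\int v_1^{2\varepsilon}dx\Big)^t\le\Lambda m^{1-\varepsilon}.
$$
Lemma \ref{limit} now gives
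$$
2\lambda_1(K_\Lambda)+\Lambda|K_\Lambda|\le2\lambda+\Lambda m .
$$
If $m<|\Omega|$, choose $\Lambda$ with $|K_\Lambda|=m$ and take $K=K_\Lambda$. If $m=|\Omega|$, let $\Lambda\to0$ and take $K=\Omega$.
\end{proof}

\begin{cor}\label{strict}
If $\Omega$ is strictly convex and contains no ball of volume $m$, then the minimizer of (\ref{FK}) is unique up to a set of zero capacity.
\end{cor}

\begin{proof}
Suppose that $K$ and $K+a$ both lie in $\Omega$, with $a\ne0$. Then $K+a/2\Subset\Omega$. By Theorem A this minimizer has an analytic boundary, on which the gradient of its eigenfunction has constant modulus. By Serrin's theorem \cite{S} it is a ball, a contradiction.
\end{proof}

\begin{cor}\label{hullcor}
Let $\Phi$ be a real functional on convex sets that is non-decreasing under inclusion, such as the diameter or the mean width. Then every minimizer of
$$
\lambda_1(D)+\Lambda|D|+\Phi(\cov(D))
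$$
among open sets $D\subset\Omega$ is convex up to a set of zero capacity. For $n=2$ and $\Lambda>0$ the same is true with the length of $\partial D$ as the last term.
\end{cor}

\begin{proof}
Consider problem (\ref{FK}) in the box $\cov(D)$ with $m=|D|$. It has a convex minimizer $K$, namely $\cov(D)$ itself if $m=|\cov(D)|$. Replacing $D$ by $K$ increases none of the three terms. So $\lambda_1(D)=\lambda_1(K)$. If $m<|\cov(D)|$, Theorem A applies. Otherwise $D$ and $\cov(D)$ have the same eigenfunction, and they differ by a set of zero capacity.

In the planar problem a minimizer is connected. Hence $\partial\cov(D)$ is not longer than $\partial D$, and the same argument applies.
\end{proof}

\end{document}
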